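\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{Families of two-convex hypersurfaces and the moduli space of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The initial data of the two-convex level set flow are the closed two-convex hypersurfaces, each of which bounds a handlebody. We study the space of all such hypersurfaces in $\R^n$, $n\ge4$, of a given genus $g\ge2$. We prove that it is path-connected, that its fundamental group is the outer automorphism group of the free group of rank $g$, and that it has no other homotopy up to degree $n-3$. In this range it is thus a classifying space for $\Out(F_g)$, and for large $g$ it has the homology of the symmetric group. As an application, there are loops of initial data that cannot be deformed so that every flow in the loop loses its handles one at a time.
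\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a compact connected domain $\Omega\subset\R^n$ with smooth boundary $\Sigma$. Both are called \textbf{two-convex} if the two smallest principal curvatures of $\Sigma$, for the inward normal, have positive sum. Such a domain is a handlebody (cf. \cite{S1}, \cite{W}, \cite{HS}), so $\pi_1(\Omega)$ is a free group $F_g$. We call $g$ the \textbf{genus}. The \textbf{level set flow} of $\Sigma$ consists of the level sets of the \textbf{arrival time function} $u:\Omega\to[0,\infty)$, and it removes the handles by pinching necks.

A single flow and its small perturbations are by now well understood. Guo \cite{G} proved that $u$ depends continuously on $\Sigma$ and that the flow is smoothly stable away from its singularities. Assuming finitely many singular times, he showed that the singular set consists of finitely many points and curves, and he gave conditions under which their types survive a perturbation. Fang, Han and Wang \cite{FHW} have since proved the finiteness. For generic $\Sigma$ the singular set is finite \cite{DHS}, and the change of topology across singularities is described in \cite{BSW}.

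The global counterpart of the stability problem is to understand arbitrary families of initial data, that is, the topology of the space
\[
\M_g^n=\{\text{two-convex closed connected hypersurfaces of genus $g$ in }\R^n\}
\]
with the $C^\infty$ topology. Buzano, Haslhofer and Hershkovits began this study. Using mean curvature flow with surgery, they found the path components for $g=0$ in \cite{BHH1} and for $g=1$ in \cite{BHH2}; see \cite{BM} for spheres and tori in three-manifolds. For $g\ge2$ we know of no published computation, even of the path components.

A \textbf{marking} of $\Omega$ is an isomorphism $\pi_1(\Omega)\cong F_g$, taken up to conjugation. The marked hypersurfaces form a principal $\Out(F_g)$-covering $\widetilde\M_g^n\to\M_g^n$. It is classified by a map
\begin{equation}\label{monodromy}
\M_g^n\longrightarrow B\Out(F_g),
\end{equation}
whose target is, by Culler and Vogtmann \cite{CV}, the orbifold moduli space of graphs of rank $g$. Our main result says that in a range growing with $n$ this map loses no information.

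\begin{thm}\label{main}
Let $n\ge4$ and $g\ge2$. Then $\widetilde\M_g^n$ is $(n-3)$-connected; equivalently, the map \eqref{monodromy} is $(n-2)$-connected. In particular, $\M_g^n$ is path-connected and
\[
\pi_1(\M_g^n)\cong\Out(F_g),\qquad \pi_i(\M_g^n)=0\quad\text{for }2\le i\le n-3.
\]
\end{thm}

The proof is completed in Section \ref{proof of main}. The restriction $n\ge4$ is necessary, since thin neighborhoods of knotted graphs make $\M_g^3$ disconnected. We do not determine the homotopy groups above degree $n-3$.

The assertion about $\pi_1$ means that every outer automorphism of $\pi_1(\Omega)$ is realized by a two-convex motion of $\Sigma$, and that this motion is unique up to deformation. For $n=4$ it gives a geometric splitting of the map from the mapping class group of $\#_g(S^2\times S^1)$ onto $\Out(F_g)$; the existence of a splitting is due to Brendle, Broaddus and Putman \cite{BBP}.

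Next, for $g\ge2i+4$ the group $H_i(\Out(F_g))$ agrees with $H_i(\operatorname{Aut}(F_g))$ by \cite{HV}, and hence with the homology of the symmetric group $\mathfrak S_g$ by the theorem of Galatius \cite{Ga}. Theorem \ref{main} therefore yields an analogue of the Madsen--Weiss theorem.

\begin{cor}\label{homology}
For $n\ge4$, $g\ge2$ and $i\le n-3$ we have $H_i(\M_g^n;\mathbb Z)\cong H_i(\Out(F_g);\mathbb Z)$. If also $g\ge2i+4$, this group is isomorphic to $H_i(\mathfrak S_g;\mathbb Z)$.
\end{cor}

The topology of $\M_g^n$ also forces singularities of the flow to occur together. Let $\beta(t)$ be the rank of $H_1(\{u>t\};\Q)\to H_1(\Omega;\Q)$. It counts the handles that survive time $t$, and it decreases from $g$ to $0$.

\begin{cor}\label{flow}
Let $n\ge4$ and $g\ge2$. There is a homotopy class of loops in $\M_g^n$ with the following property: for each $0<j<g$, every loop in the class contains a hypersurface whose function $\beta$ omits the value $j$. The flow of that hypersurface loses at least two handles at one instant.
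\end{cor}

This is deduced in Section \ref{pinching} from the stability of the arrival time proved in \cite{G}.

Since the level set flow cuts the handles that we want to keep, the proof of Theorem \ref{main} uses a substitute. We retain one feature of $-u$: at each critical point its Hessian has at least $n-1$ positive eigenvalues. Section \ref{shrinking} shows that a family of domains carrying such functions can be shrunk to a family of thin two-convex domains. In Section \ref{cuts} we slice the thin domains into simply connected pieces, and show that the sliced domains with a given dual graph form a highly connected space. Section \ref{assembly} assembles these spaces over the category of graphs.

Several ingredients have a history. Thin handles that preserve partial convexity go back to Lawson--Michelsohn \cite{LM} and Sha \cite{S2}, and the functions that we call two-convex are studied in \cite{S1}, \cite{W} and \cite{HL}. Shrinking onto the skeleton is modeled on the treatment of $J$-convex functions by Cieliebak and Eliashberg \cite{CE}. The Morse theory of sections and the link between two-convexity and nonpositive curvature come from \cite{Gr} and \cite{ABB}. Passing from systems of cuts to graphs follows Hatcher \cite{H} and Giansiracusa \cite{Gi}.

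\section{Two-convex domains and admissible functions}\label{preliminaries}

This section fixes the terminology and proves two facts about a single two-convex domain, Lemma \ref{slab} and Lemma \ref{convex function}.

A \textbf{domain} is a compact submanifold of $\R^n$ of codimension zero with smooth boundary, and $\nu$ is its outward unit normal. A \textbf{family} depends smoothly on a parameter $z$ in a compact manifold $Z$; we often omit $z$ from the notation. All our spaces are defined by open conditions, so continuous families and homotopies can be smoothed. A \textbf{ramp at $c$} is a smooth convex function $\theta:\R\to[0,\infty)$ whose zero set is $(-\infty,c]$.

\subsection{Admissible pairs}

\begin{defn}
A $C^2$ function $f$ is \textbf{two-convex} at a point if $\tr_P\nabla^2f>0$ there for every two-plane $P$.

A smooth function $f$ on a compact manifold $\Omega$ is \textbf{outward} if $Vf>0$ on $\partial\Omega$ for some outward pointing vector field $V$. It is \textbf{unimodal} if moreover it has exactly one critical point, and this is a nondegenerate minimum.

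A pair $(\Omega,f)$ consisting of a domain and an outward function is \textbf{admissible} if $\nabla^2f$ has at least $n-1$ positive eigenvalues at each critical point. It is a \textbf{two-convex pair} if $\Omega$ and $f$ are two-convex and $\partial_\nu f>0$.
\end{defn}

Two-convex pairs are admissible. Unlike two-convexity, admissibility is invariant under diffeomorphisms. An outward function with positive definite Hessian on a connected domain is unimodal, because the basins of its minima are disjoint open sets covering the domain.

We shall use three elementary constructions repeatedly.

\emph{Exponentials.} Suppose that on a compact set
\begin{equation}\label{tangential}
\tr_P\nabla^2F>0\quad\text{for all two-planes }P\subset\ker dF .
\end{equation}
Since $\nabla^2e^{AF}=Ae^{AF}(\nabla^2F+A\,dF\otimes dF)$, the function $e^{AF}$ is two-convex on that set for large $A$. Applied to the signed distance, this gives every two-convex domain a defining function $\varphi$, negative inside, which is two-convex near the boundary.

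\emph{Collar functions.} Given a defining function $\varphi$, let $b=\theta(\varphi)$, where $\theta$ is a ramp at a negative number close to $0$. Let $f$ be outward. If the support of $b$ is thin enough, then for all $A\ge0$ the function $f+Ab$ is outward and has no critical point in that support. For large $A$ it increases on $\partial\Omega$ along any prescribed outward vector field. If $\Omega$ is two-convex and $\varphi$ is as above, then $\tr_P\nabla^2b\ge0$. In particular, $|x|^2+Ab$ turns any family of two-convex domains into a family of two-convex pairs.

\emph{Smoothed maxima.} Given $\kappa>0$, take a smooth even convex function $\ell$ with $\ell(s)=|s|$ for $|s|\ge\kappa$, and put $M(a,b)=\frac12(a+b+\ell(a-b))$. Then $M$ is convex, $\max\le M\le\max+\kappa$, and $M=\max$ where $|a-b|\ge\kappa$. The partial derivatives $M_1,M_2$ are nonnegative with sum one, and
\begin{equation}\label{max}
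\nabla^2M(F_1,F_2)\ge M_1\nabla^2F_1+M_2\nabla^2F_2 .
\end{equation}

\subsection{Slabs}

\begin{lem}\label{slab}
Let $\Omega$ be two-convex, and let $a\le b$ be regular values of $x_n|_{\partial\Omega}$. Then the fundamental group of each component of $\Omega\cap\{a\le x_n\le b\}$ injects into that of $\Omega$.
\end{lem}

\begin{proof}
Thickening the slab and rotating $\Omega$ slightly, we may assume that $a<b$ and that $x_n|_{\partial\Omega}$ is Morse. Now increase $b$. By Morse theory on manifolds with boundary, the homotopy type changes only at critical points where the inward normal is $e_n$, and there a cell is attached whose dimension is the Morse index. At such a point the Hessian of $x_n|_{\partial\Omega}$ is the second fundamental form, so the index is at most one. The same holds when $a$ is decreased. Thus $\Omega$ arises from the slab, up to homotopy, by attaching cells of dimension zero and one.
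\end{proof}

\subsection{Simply connected domains}

By the theorem of Alexander, Berg and Bishop \cite{ABB}, a smooth Euclidean domain with at most one negative principal curvature at each boundary point is locally CAT(0) in its length metric. If it is simply connected, it is CAT(0) by the Cartan--Hadamard theorem \cite[II.4.1]{BH}.

\begin{lem}\label{convex function}
Let $m\ge3$. Every family of connected, simply connected, two-convex domains in $\R^m$ carries a family of smooth functions $w$ with $\nabla^2w>0$ and $\partial_\nu w>0$.
\end{lem}

\begin{proof}
The conditions on $w$ are open and convex, so by a partition of unity on $Z$ it suffices to treat one domain $\Omega$. Fix an interior point $p$, and a smooth function $\varphi$ which equals the signed distance near $\partial\Omega$ and is negative inside. For small $\delta>0$ the closed $\delta$-neighborhood $\Omega^\delta$ is two-convex, so its length metric $d$ is CAT(0). Hence $v=\frac12d(p,\cdot)^2$ satisfies $v''\ge1$ along unit speed geodesics. Segments are geodesics, so $\nabla^2v\ge I$ in the interior, in the sense of distributions. The constants below do not depend on $\delta$.

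If $x,y\in\Omega^\delta$ are close, the segment joining them stays within $C|x-y|^2$ of $\Omega^\delta$. Projecting it to $\Omega^\delta$ gives $d(x,y)\le|x-y|+C|x-y|^3$. By the parallelogram law, a unit speed geodesic $\gamma$ then satisfies
\[
|\gamma(s+r)-2\gamma(s)+\gamma(s-r)|\le Cr^2 ,
\]
so $\gamma'$ is $C$-Lipschitz.

Let $x$ be a point of differentiability of $v$ with $|\varphi(x)|<\delta$, and let $\gamma:[0,l]\to\Omega^\delta$ be the geodesic from $p$ to $x$. Then $C^{-1}\le l\le C$ and $\nabla v(x)=l\gamma'(l)$. For $r=\sqrt\delta$ we have
\[
\delta\ge\varphi(\gamma(l-r))\ge-\delta-r\,\nabla\varphi(x)\cdot\gamma'(l)-Cr^2 ,
\]
and so $\nabla v\cdot\nabla\varphi\ge-C\sqrt\delta$ at $x$. The mollification $\tilde v$ of $v$ at scale $\delta/2$ therefore satisfies $\nabla^2\tilde v\ge I$ on $\Omega$ and $\partial_\nu\tilde v\ge-C\sqrt\delta$ on $\partial\Omega$. Take $w=\tilde v+\epsilon\varphi$, choosing first $\epsilon$ with $\epsilon|\nabla^2\varphi|\le\frac12$ and then $\delta\ll\epsilon^2$.
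\end{proof}

\section{Shrinking onto the skeleton}\label{shrinking}

The goal of this section is Proposition \ref{deformation}, which deforms admissible pairs into thin two-convex pairs. In a family the critical points degenerate, and the gradient lines between them break. We deal with this by describing the deformation through two auxiliary functions, a Lyapunov function and a barrier. Both are subject to convex conditions, so they need only be constructed near one parameter at a time.

\subsection{The skeleton}

Call an admissible pair $(\Omega,f)$ \textbf{tame} if $\partial_\nu f>0$ and $f$ has finitely many critical points. Write $X=\nabla f$, and let $\Phi_s$ be its flow. The \textbf{skeleton} $K$ is the set of points whose forward orbit never leaves $\Omega$. It is a compact subset of the interior, and it is the union of the stable sets
\[
W(q)=\{x:\Phi_s(x)\to q\text{ as }s\to\infty\}
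\]
of the critical points. Leaving $\Omega$ is an open condition, so for a tame family the set $\mathbf K=\{(z,x):x\in K_z\}$ is compact.

\begin{lem}\label{generic}
A family of admissible pairs with $\partial_\nu f_z>0$ becomes tame after an arbitrarily $C^2$-small change of the functions. One can also arrange that every orbit meets every hyperplane $\{x_n=c\}$ in a countable set.
\end{lem}

\begin{proof}
Approximate $f_z$ by polynomials $P_z$ of bounded degree. Let $J=n+\dim Z+1$, let $D$ exceed $J$ and the degrees of the $P_z$, and consider
\[
f_z=P_z+\epsilon\sum_ix_i^D+p ,
\]
where $\epsilon>0$ is small and $p$ is a small polynomial of degree at most $J$. The leading terms of the equations $\partial_if_z=0$ are multiples of $x_i^{D-1}$, so they have finitely many solutions.

The $j$-th derivative $X^jx_n$ of the height along the flow equals $\nabla^jf_z(X,\dots,X,e_n)$ plus terms involving fewer derivatives of $f_z$. Where $X\ne0$, the map $(z,x,p)\mapsto(X^jx_n)_{1\le j\le J}$ is therefore a submersion in $p$. By Sard's theorem and the choice of $J$, for almost every $p$ it has no zero with $X\ne0$. Then $x_n$ is a nonconstant analytic function along every nonconstant orbit.
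\end{proof}

\begin{lem}\label{stable set}
Let $q$ be a critical point of a tame pair. Then $W(q)$ consists of $q$ and at most two other orbits. Near any compact set $L\subset W(q)$ there is a $C^2$ map $Y$ into $\R^n$ such that:
\begin{enumerate}
\item $Y$ vanishes exactly on $W(q)$, and $dY$ has rank at least $n-1$;
\item $X|Y|^2\ge0$;
\item $|dY(X)|\le C|Y|+\varepsilon|X|$, where $\varepsilon$ is a continuous function vanishing on $L$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\nabla^2f(q)>0$, take $Y=x-q$. Otherwise exactly one eigenvalue is nonpositive. By the center-stable manifold theorem \cite{K}, there is a locally invariant $C^3$ curve through $q$ tangent to its eigenline. Choose coordinates $(t,y)\in\R\times\R^{n-1}$, orthonormal at $q=0$, in which the curve is $\{y=0\}$. Near $q$ we then have
\[
|Xy|\le C|y|,\qquad X|y|^2\ge c|y|^2,\qquad Xt=a(t)+O(|y|),
\]
where $a(t)\ne0$ for $t\ne0$. An orbit tending to $q$ must eventually lie on a half of the curve where $ta(t)<0$. This proves the first assertion. As $f$ increases along orbits, $W(q)\setminus\{q\}$ coincides near $q$ with the union of these halves.

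Put $\psi(t)=\int_0^ta^2$ on each half where $ta(t)>0$, put $\psi=0$ otherwise, and set $Y=(y,\psi(t))$. Properties (1) and (3) are clear. Property (2) holds near $q$ because
\[
X|Y|^2\ge c|y|^2+2|\psi||a|^3-C|\psi|a^2|y|\ge2|\psi||a|^3-C'\psi^2a^4\ge0 .
\]
Finally, $\Phi_T(L)$ is close to $q$ for large $T$, and $Y\circ\Phi_T$ has the three properties near $L$.
\end{proof}

In particular, $K$ is a finite union of orbits, and away from the critical points it is a smooth embedded curve.

\subsection{Lyapunov functions}

A $C^2$ function $h$ is \textbf{Lyapunov} on a compact set if, for some positive constants $c$ and $C$,
\begin{equation}\label{Lyapunov}
Xh\ge c|X|^2,\qquad|\nabla h|\le C|X|
\end{equation}
on that set. This is a convex condition, and $f$ satisfies it.

If $h$ is smooth and Lyapunov on $\Omega$, then $(N,h)$ is admissible for every domain $N\subset\Omega$ along whose boundary $X$ points outward. Indeed, $h$ has the same critical points as $f$. Let $\mathsf A$ and $\mathsf B$ be the Hessians of $f$ and $h$ at one of them. Then $\langle\mathsf Bv,\mathsf Av\rangle\ge c|\mathsf Av|^2$ by \eqref{Lyapunov}. For $v\ne0$ in the sum of the positive eigenspaces of $\mathsf A$, it follows that
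\[
\langle\mathsf Bv,v\rangle=2\int_{-\infty}^0\langle\mathsf Be^{s\mathsf A}v,\mathsf Ae^{s\mathsf A}v\rangle\,ds>0 .
\]

\begin{lem}\label{Lyapunov family}
Let $(\Omega_z,f_z)$ be a tame family, with $f_z$ two-convex for $z$ in a closed set $Z_0$. Then there is a family of smooth Lyapunov functions $h_z$ on $\Omega_z$ such that $h_z$ is two-convex on $K_z$, and $h_z=f_z$ for $z\in Z_0$.
\end{lem}

\begin{proof}
Near $Z_0$ take $h_z=f_z$. By a partition of unity on $Z$, it remains to construct $h_z$ for $z$ near a given $z_0$.

For a critical point $q$ of $f_{z_0}$, let $\mathsf A_q$ be the Hessian and $\Pi_q$ the orthogonal projection onto the sum of its positive eigenspaces. Set
\[
h^0_z=f_z+A\sum_q\chi_q|\Pi_qX_z|^2 ,
\]
where the cutoffs $\chi_q$ have disjoint supports and equal one near $q$. The Hessian of $h^0_{z_0}$ at $q$ is $\mathsf A_q+2A\mathsf A_q\Pi_q\mathsf A_q$. Fix $A$ so large that $h^0_{z_0}$ is two-convex at each $q$. Since $\Pi_q\mathsf A_q\ge0$, on the support of $\chi_q$ we have
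\[
X_zh^0_z\ge|X_z|^2\bigl(1-2A|\nabla^2f_z-\mathsf A_q|-A|X_z||\nabla\chi_q|\bigr).
\]
Using a logarithmic cutoff, we make both the support of $\chi_q$ and the quantity $|x-q||\nabla\chi_q|$ as small as we wish. Then $X_zh^0_z\ge\frac12|X_z|^2$ for $z$ near $z_0$, and clearly $|\nabla h_z^0|\le C|X_z|$.

The points of $K_{z_0}$ where $h^0_{z_0}$ is not two-convex form a compact set containing no critical point. Let $\chi\ge0$ equal one on this set and vanish near the critical points. Let $\zeta\in C_c^\infty(\R)$ satisfy $\zeta(s)=s$ near $0$. With $r$ the distance to $K_{z_0}$, put
\[
k=A'\chi\,\eta^2\zeta(r^2/\eta^2).
\]
For small $\eta$ this function is smooth and $|\nabla k|=O(\eta)$, while $\tr_P\nabla^2k\ge2A'\chi$ on $K_{z_0}$. Choose $A'$ large and then $\eta$ small. Then $h_z=h^0_z+k$ is Lyapunov for $z$ near $z_0$. It is two-convex on $K_z$ for $z=z_0$, and hence for nearby $z$ by the compactness of $\mathbf K$.
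\end{proof}

\subsection{Barriers}

In this subsection the tame pair $(\Omega,f)$ is fixed. The next lemma gives a function a logarithmic pole along one stable set while keeping all its level sets two-convex.

\begin{lem}\label{pole}
Let $S\subset Q\subset\Omega$ be compact sets, and let $q$ be a critical point such that $L=Q\cap W(q)$ is compact. Let $G$ be Lyapunov on $Q$ and two-convex on $S$. Then for every neighborhood $O$ of $L$ there is a $C^2$ function $F\le G$ on $Q\setminus L$ such that:
\begin{enumerate}
\item $F=G$ outside $O$, and $F\to-\infty$ at $L$;
\item $F$ is Lyapunov on compact subsets of $Q\setminus L$;
\item $F$ satisfies \eqref{tangential} on $S\setminus L$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $L\neq\emptyset$, that $O$ is compact and contains no critical point other than $q$, and that the map $Y$ of Lemma \ref{stable set} is defined near $O$. Put $\rho=|Y|$. At a point of $O$ with $\rho>0$, and for a two-plane $P$, write
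\[
b=\bigl|dY|_P\bigr|^2,\qquad e=\bigl|d\rho|_P\bigr|^2\le b
\]
in the Hilbert--Schmidt norm. The rank condition gives constants with $0<b_0\le b\le b_1$, and differentiation gives
\begin{equation}\label{Hessian of rho}
\tr_P\nabla^2\rho\ge\frac{b-e}{\rho}-C_0 .
\end{equation}

\emph{Claim.} There is $\mu>0$ such that $b-e\ge\mu$ whenever $x\in Q\cap O$, $0<\rho\le\mu$, $a\ge\rho/\mu$ and $P\subset\ker(dG+a\,d\rho)$.

If not, there are sequences $x_i,a_i,P_i$ with $\rho_i\to0$, $a_i/\rho_i\to\infty$ and $b_i-e_i\to0$. Passing to a subsequence, let $x_i\to x\in L$, $P_i\to P$ and $Y(x_i)/\rho_i\to\omega$. Then $dY_x(P)\subset\R\omega$. By the rank condition, $\ker dY_x$ is a line contained in $P$.

For large $i$ we have $e_i\ge b_0/2$. Since $a_i\,d\rho=-dG$ on $P_i$, it follows that $a_i\le C|X(x_i)|$. Hence $\rho_i/|X(x_i)|\to0$, and the covector $\xi_i=dG+a_i\,d\rho$ has norm at most $C|X(x_i)|$. Let $v_i=X(x_i)/|X(x_i)|$. By Lemma \ref{stable set}(3), $dY(v_i)\to0$, so the distance from $v_i$ to $P_i$ tends to zero. As $\xi_i$ vanishes on $P_i$, we get $\xi_i(v_i)=o(|X(x_i)|)$. On the other hand, $X\rho\ge0$ gives $\xi_i(v_i)\ge dG(v_i)\ge c|X(x_i)|$. This contradiction proves the claim.

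Choose $\gamma>0$ with $\tr_P\nabla^2G\ge\gamma$ on $S$. Then choose $\alpha\in(0,\frac12)$ and $\rho_0\in(0,\mu)$ such that $\rho>\rho_0$ on $Q\cap\partial O$ and
\begin{equation}\label{constants}
C_0\rho_0+2\alpha b_1\le\tfrac12\min\{\mu,\gamma\mu\}.
\end{equation}
Let $\chi\ge0$ be a cutoff equal to one on $[0,\rho_0/2]$ and to zero on $[\rho_0,\infty)$. For $0<\delta\le\epsilon$ define
\[
a(s)=\chi(s)\bigl(\epsilon s^{-\alpha}+\delta s^{-1}\bigr),\qquad F=G-\int_\rho^{\rho_0}a(s)\,ds\quad\text{in }O ,
\]
and $F=G$ elsewhere. Property (1) is clear, and (2) follows from $XF\ge XG$. Fix $\epsilon$ so small that $F$ is two-convex at the points of $S\cap O$ where $\rho\ge\rho_0/2$.

Now let $x\in S\cap O$ with $0<\rho<\rho_0/2$, and let $P\subset\ker dF$. Put $\lambda=-\rho a'/a\in[\alpha,1]$. Since $a^2e\le|dG|^2$ and $a\ge\epsilon\rho^{-\alpha}$, there is $\rho_1>0$, independent of $\delta$, such that $e\le2\alpha b_1$ when $\rho\le\rho_1$. Choose $\delta$ so small that $\lambda\le2\alpha$ when $\rho\ge\rho_1$. Then $\lambda e\le2\alpha b_1$ in both cases, and \eqref{Hessian of rho} gives
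\[
\tr_P\nabla^2F\ge\gamma+\frac a\rho\bigl(b-e-C_0\rho_0-2\alpha b_1\bigr).
\]
If $a\ge\rho/\mu$, the bracket is positive by the claim and \eqref{constants}. If $a<\rho/\mu$, the right side is at least $\gamma/2$ by \eqref{constants}. This proves (3).
\end{proof}

\begin{lem}\label{barrier}
Let $h$ be Lyapunov on $\Omega$ and two-convex on a compact set $S$, and let $U$ be an open neighborhood of $K$. Then there is a $C^2$ function $G\ge0$ on $\Omega$ such that
\begin{equation}\label{barrier conditions}
\begin{gathered}
K\subset\{G=0\}\subset U,\qquad XG>0\ \text{ on }\{G>0\},\\
G\text{ is two-convex on }S\cap\{G>0\}.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
List the critical points $q_1,\dots,q_l$ so that $f(q_j)$ is nondecreasing. Each orbit in $W(q_j)\setminus\{q_j\}$ issues from an earlier critical point, so $K_j=W(q_1)\cup\dots\cup W(q_j)$ is compact.

We construct $C^2$ functions $G_j\ge0$ with $K_j\subset\{G_j=0\}\subset U$, which are Lyapunov on compact subsets of $\{G_j>0\}$ and two-convex on $S\cap\{G_j>0\}$. Start with $G_0=h-\min h+1$.

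Given $G_{j-1}$, choose $\eta>0$ with $\{G_{j-1}\le2\eta\}\subset U$, and let $Q=\{G_{j-1}\ge\eta\}$. The set $L=Q\cap W(q_j)=Q\cap K_j$ is compact. Lemma \ref{pole}, applied to $G_{j-1}$ and $S\cap Q$ with $O\subset U$, provides a function $F$. The set $Q'=\{x\in Q\setminus L:F(x)\ge2\eta\}$ is compact and lies in $\{G_{j-1}\ge2\eta\}$. Choose $A$ so that $e^{AF}$ is two-convex on $S\cap Q'$, and a ramp $\theta$ at $e^{2A\eta}$. Define $G_j=\theta(e^{AF})$ on $Q'$ and $G_j=0$ elsewhere. The zero set of $G_j$ contains $K_j$ and lies in $\{G_{j-1}\le2\eta\}\cup O$. This completes the induction, and $G=G_l$ is as required.
\end{proof}

\subsection{Deformation of families}

\begin{prop}\label{deformation}
Let $(\Omega_z,f_z)$ be a tame family which consists of two-convex pairs over a closed set $Z_0\subset Z$. Let $U$ be a neighborhood of $\mathbf K$ in $Z\times\R^n$. Then the family is homotopic, through admissible pairs with decreasing domains, to a family of two-convex pairs with domains $N_z\subset U_z$. For $z\in Z_0$ the domains remain two-convex throughout.
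\end{prop}

\begin{proof}
Let $h_z$ be given by Lemma \ref{Lyapunov family}. Shrink $U$ to an open set whose closure lies in the interiors of the domains and on whose closure $h_z$ is two-convex. Let $S$ be the union of $\overline U$ and $\{(z,x):z\in Z_0,\ x\in\Omega_z\}$.

We first find a smooth family $G_z$ satisfying \eqref{barrier conditions} for $K_z,U_z,S_z$. Given $z_0$, take $G$ from Lemma \ref{barrier} and $\eta>0$ with $\{G\le2\eta\}\subset U_{z_0}$. Let $\tilde G$ be a smooth $C^2$ approximation of $G$, and $\theta$ a ramp at $\eta$. Since $\mathbf K$ and $S$ are compact and $U$ is open, $\theta(\tilde G)$ satisfies \eqref{barrier conditions} for all $z$ near $z_0$. All its derivatives vanish on its zero set. A partition of unity on $Z$ therefore gives $G_z$.

Choose defining functions $\varphi_z$ and constants $s_0>2\kappa>0$ with the following properties. The set $\{G_z\le s_0\}$ lies in $U_z$. The collar $\{\varphi_z\ge-3\kappa\}$ misses $U_z$, and on it $X_z\varphi_z>0$. For $z\in Z_0$, $\varphi_z$ is two-convex on this collar. Using the smoothed maximum with parameter $\kappa$, put
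\[
\Omega_{z,s}=\{x\in\Omega_z:M(\varphi_z,G_z-s)\le0\},\qquad s\ge s_0 .
\]
At a zero of $M$, any argument with a nonzero partial derivative lies in $[-2\kappa,0]$. So the point is in the collar if $M_1\ne0$, and in $\{G_z>0\}$ if $M_2\ne0$. Consequently the $\Omega_{z,s}$ form a smooth family of domains, and $X_z$ points outward along their boundaries. For $z\in Z_0$ they are two-convex by \eqref{max}.

For large $s$ we have $\Omega_{z,s}=\Omega_z$. The domain $N_z=\Omega_{z,s_0}=\{G_z\le s_0\}$ lies in $U_z$, so it is two-convex for every $z$. On $N_z$, deform $f_z$ linearly to $h_z$; this is a path of Lyapunov functions, hence of admissible pairs. Finally add a collar function to achieve $\partial_\nu h_z>0$.
\end{proof}

\begin{cor}\label{consequences}
\leavevmode
\begin{enumerate}
\item If a family of marked two-convex pairs over $S^d$ extends over $D^{d+1}$ as a family of marked admissible pairs, then the family of domains is null-homotopic in $\widetilde\M_g^n$.
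\item If $(B_z,f_z)$ is an admissible family with $B_z$ connected and simply connected, then $f_z$ is homotopic, through admissible functions on $B_z$, to a family of unimodal functions.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases we first achieve $\partial_\nu f_z>0$ by adding a collar function, which in (1) is multiplied by a cutoff in $z$ vanishing near $S^d$. Lemma \ref{generic} then makes the family tame. Now (1) is Proposition \ref{deformation} with $Z_0=S^d$.

For (2), apply the proposition with $Z_0=\emptyset$. Then deform the functions linearly, through two-convex pairs, to the unimodal functions of Lemma \ref{convex function}. Pull the whole homotopy back to $B_z$ by diffeomorphisms that follow the motion of the domains.
\end{proof}

\section{Cut systems}\label{cuts}

In the rest of the paper $n\ge4$. We now attach graphs to admissible pairs. Proposition \ref{existence of cuts} shows that this can be done coherently over any family of two-convex domains. Proposition \ref{connectivity} shows that in low degrees the graph is all that remains.

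\begin{defn}
A \textbf{cut system} of a connected admissible pair $(\Omega,f)$ is a compact hypersurface $\sigma\subset\Omega$, transverse to $\partial\Omega$ and with $\partial\sigma=\sigma\cap\partial\Omega$, such that $f$ is unimodal on each component of $\sigma$, and each component of $\Omega\setminus\sigma$ is simply connected.
\end{defn}

The components of $\sigma$ are discs. We call the components of $\Omega\setminus\sigma$ \textbf{pieces}. The \textbf{dual graph} has a vertex for each piece and an edge for each disc. By van Kampen's theorem, its fundamental group is identified with $\pi_1(\Omega)$ up to conjugation.

\subsection{Existence in families}

\begin{prop}\label{existence of cuts}
Every family of connected two-convex domains is homotopic, through two-convex domains, to a family $N_z$ with the following property. There are two-convex pairs $(N_z,f_z)$, a finite open cover $\{Z_i\}$ of $Z$, and pairwise disjoint finite sets $T_i\subset\R$, such that
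\[
\sigma_i(z)=N_z\cap\{x_n\in T_i\}
\]
is a cut system of $(N_z,f_z)$ for $z\in Z_i$. Where several of the $\sigma_i(z)$ are defined, their union is also a cut system.
\end{prop}

\begin{proof}
\emph{Step 1: the domains.} Turn the given domains $\Omega_z$ into two-convex pairs and apply Lemma \ref{generic}. By Lemma \ref{stable set}, each set $K_z\cap\{x_n=c\}$ is countable.

Let $\delta>0$ be less than half the distance from $K_z$ to $\partial\Omega_z$ for all $z$, and let $U$ be the $\eta$-neighborhood of $\mathbf K$. If $\eta$ is small, every connected subset of $U_z$ on which $x_n$ varies by at most $\eta$ has diameter less than $\delta$. Otherwise a Hausdorff limit would give a continuum with more than one point in some $K_z\cap\{x_n=c\}$. Every such subset therefore lies in a ball contained in $\Omega_z$.

Apply Proposition \ref{deformation} with $Z_0=Z$ to obtain $N_z\subset U_z$. The inclusion $N_z\subset\Omega_z$ is a homotopy equivalence. Consider a slab $N_z\cap\{a\le x_n\le b\}$ between regular heights with $0\le b-a\le\eta$. A loop in it is null-homotopic in $\Omega_z$, hence in $N_z$, and hence in the slab by Lemma \ref{slab}. So the components of all these slabs, including the slices, are simply connected.

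For each $z$, Sard's theorem gives a finite set of regular heights which divides $N_z$ into slabs of width less than $\eta$. This property survives small changes of $z$ and of the heights. We thus find a cover $\{Z_i\}$ and disjoint sets $T_i$ having the property for $z\in\overline{Z_i}$.

\emph{Step 2: the functions.} We look for a family $h_z$ with $\nabla^2h_z>0$ on $N_z$ whose restriction to $\sigma_i(z)$, $z\in\overline{Z_i}$, has positive outward normal derivative. These conditions are convex, and they persist for nearby $z$. So we may fix $z$ and treat the finite set $T$ of all heights occurring there.

Let $c\in T$. The second fundamental form of the boundary of the slice $N\cap\{x_n=c\}$ is a positive multiple of a restriction of that of $\partial N$. Its components are therefore simply connected two-convex domains in $\R^{n-1}$. Let $w_c$ be a smooth function on $N$ which restricts on each of them to a function given by Lemma \ref{convex function}. Put
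\[
F_1=w_c+A(x_n-c)^2,\qquad F_2=\epsilon|x|^2+B(x_n-c)^2-C,\qquad0<\epsilon\le1 .
\]
For large $A$ and small $r$ we have $\nabla^2F_1>0$ where $|x_n-c|\le2r$, and this slab contains no other height from $T$. Choose $C$ so that $F_2\le F_1-1$ on the slice, and then $B$ so that $F_2\ge F_1+1$ where $|x_n-c|\ge r$. By \eqref{max}, the smoothed maximum $h_c=M(F_1,F_2)$ with $\kappa=1$ has positive definite Hessian on $N$. It equals $w_c$ at height $c$, and it equals $\epsilon|x|^2$ plus a constant at each other height in $T$. For small $\epsilon$, the sum $h=\sum_{c\in T}h_c$ is as required.

The function $h_z$ is unimodal on each component of $\sigma_i(z)$. Set $f_z=h_z+A'b_z$ with a collar function $b_z$. If the collar is thin, $f_z$ is still unimodal on these components, and if $A'$ is large, $(N_z,f_z)$ is a two-convex pair.
\end{proof}

\subsection{Cut systems with a given dual graph}

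Let $\Gamma$ be a finite connected graph; loops, multiple edges and all valences are allowed. Denote by $\E(\Gamma)$ the space of triples $(\Omega,f,\sigma)$ consisting of an admissible pair and a cut system, together with an isomorphism of the dual graph with $\Gamma$. It is nonempty: take a regular neighborhood of an embedded copy of $\Gamma$, a Morse function for its handle decomposition, and the cocores of the one-handles.

\begin{prop}\label{connectivity}
The space $\E(\Gamma)$ is $(n-4)$-connected. If $\Gamma$ has only one vertex, it is $(n-3)$-connected.
\end{prop}

\begin{proof}
Take a family in $\E(\Gamma)$ over $S^d$, with $d$ in the stated range. We deform it to a constant family. All choices below are made smoothly in the parameter. Orient the edges of $\Gamma$, which coorients the discs.

\emph{Step 1: a saddle on each disc.} Let $t$ be a defining function of $\sigma$ near $\sigma$. For small $\tau$, the function $f$ is unimodal on each component of $\{t=c\}$, $|c|\le3\tau$. Near each disc the minima form a curve $\gamma$ transverse to the slices. Let $m(t)$ be the minimum value. Then $f_0=f-m(t)$ is comparable to the squared distance from $\gamma$.

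Choose a vector field $R$ tangent to the slices, zero on $\gamma$ and outward along $\partial\Omega$, with $Rf_0\ge cf_0$. Choose a vector field $T$ tangent to $\gamma$ and to $\partial\Omega$, with $Tt=1$. Then $|Tf_0|\le Cf_0$. After decreasing $\tau$, the field $V=R-tT$ satisfies
\[
Vt=-t,\qquad Vf_0\ge\tfrac c2f_0 .
\]
Adding to $f$ a function of $t$ supported in $|t|<3\tau$ keeps us in $\E(\Gamma)$, since a function that is unimodal on all slices is automatically admissible there. So we may assume that $f=f_0-t^2$ for $|t|\le2\tau$. In this region $f$ has one critical point $p_e$ on each disc $D_e$, and $Vf>0$ elsewhere. The Hessian at $p_e$ is positive on $TD_e$ and negative on $T\gamma$, and these two subspaces are orthogonal with respect to it. Extend $V$ near $\partial\Omega$ as an outward field with $Vf>0$.

\emph{Step 2: one minimum in each piece.} The field $V$ points out of $\Omega\setminus\{|t|<\tau\}$ along all faces. Round the corners, keeping $V$ outward, and let $B$ be a component of the result. It is simply connected, and $(B,f)$ is admissible. Corollary \ref{consequences}(2) gives admissible functions $f_s$, $0\le s\le1$, on $B$, starting at $f$ and ending at a unimodal function. Adding collar functions for $s$ away from $0$, we arrange that $Vf_s>0$ on a collar of $\partial B$.

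Let $\chi$ be a cutoff on $B$ which is one outside this collar and zero near $\partial B$, with $V\chi\le0$. Choose $C$ with $f_s-Cs\le f$, and replace $f$ on $B$ by
\[
\chi\,(f_s-Cs)+(1-\chi)f .
\]
On the collar this function increases strictly along $V$, so we have a homotopy in $\E(\Gamma)$. At its end the only critical points are the saddles $p_e$ and one nondegenerate minimum $p_v$ in each piece.

\emph{Step 3: an embedded graph.} The ordered configuration spaces of $\R^n$ are $(n-2)$-connected. Applying ambient isotopies, we may therefore assume that the points $p_v$ do not depend on the parameter. The same gluing as in Step 2, with the field $x-p_v$, deforms $f$ so that it equals $|x-p_v|^2$ plus a constant near a fixed small closed ball $B_v$ centered at $p_v$.

Extend $V$ over $\Omega$ so that $V=x-p_v$ near $B_v$ and $Vf>0$ off the critical points. Since $Vt=-t$, no orbit crosses $\sigma$, and the orbits issuing from $p_e$ lie in $D_e$. The two orbits tending to $p_e$ therefore issue from the minima of the adjacent pieces. Outside the balls, these orbits and the points $p_e$ form disjoint arcs $\gamma_e$, radial near their ends. Parametrize them by $[-1,1]$ with $\gamma_e(0)=p_e$.

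By Lemma \ref{arcs} in the appendix, this family of arc systems is null-homotopic. Keep the arcs radial, with unit speed, near their ends. The null-homotopy is then induced by ambient isotopies that preserve $|x-p_v|$ near $B_v$. Applying them, we may assume that the arcs do not depend on the parameter.

Near $p_e$ take fixed coordinates $(t,y)$ in which $\gamma_e$ is the $t$-axis. The disc $D_e$ is locally a graph $t=\psi(y)$ with $\psi(0)=0$. The flow of a cutoff of $-\psi(y)\partial_t$ fixes the arc and moves the disc to $\{t=0\}$ near $p_e$.

\emph{Step 4: contraction.} Let $K'$ be the union of the balls and the arcs. Choose one vector field $V_0$ near $K'$, independent of the parameter, which equals $x-p_v$ near $B_v$, equals $y\cdot\partial_y-t\partial_t$ near $p_e$, and along $\gamma_e\setminus\{p_e\}$ is tangent and directed toward $p_e$. By the description of the Hessian in Step 1, there is a fixed neighborhood of $K'$ in which $V_0f>0$ off the critical points, for all parameters.

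Interpolating with a cutoff, we may assume that $V=V_0$ near $K'$. The field $V$ is still outward and tangent to $\sigma$, and $Vf>0$ off the critical points. The points whose forward orbit stays in $\Omega$ now form a fixed graph $K\subset K'$.

Flow one domain of the family backward for a long time. The result is a neighborhood $N$ of $K$, so thin that on it $V=V_0$ and $\sigma$ is independent of the parameter. For every parameter, each orbit in $\Omega\setminus K$ crosses $\partial N$ and $\partial\Omega$ exactly once. Interpolating between the two crossing times shrinks $\Omega$ to $N$ through domains along whose boundary $V$ points outward. Restricting $f$ and $\sigma$ to them gives a homotopy in $\E(\Gamma)$.

Now only $f$ depends on the parameter. It satisfies $V_0f>0$ off the zeros of $V_0$, it is critical at these zeros, and its Hessian is positive at each $p_v$ and on each $T_{p_e}D_e$. These conditions are convex and imply that $(N,f,\sigma\cap N)\in\E(\Gamma)$. A linear homotopy completes the contraction.
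\end{proof}

\section{The space of two-convex hypersurfaces}\label{assembly}

In this section $g\ge2$. We describe the category of marked graphs, prove Theorem \ref{main} and Corollary \ref{flow}, and supply the lemma on arcs that was used above.

\subsection{Marked graphs}

Let $\mathcal G$ be the category whose objects are finite connected graphs with a marking by $F_g$. A morphism $\Gamma\to\Gamma'$ is the collapse of a forest in $\Gamma$, followed by an isomorphism onto $\Gamma'$, compatible with the markings. Let $\mathcal G_1$ be the full subcategory of graphs without separating edges, and $\mathcal G_2\subset\mathcal G_1$ that of graphs whose vertices all have valence at least three. The category $\mathcal G_2$ is equivalent to the poset whose realization is the spine of Outer space. The theorem of Culler and Vogtmann \cite{CV} says that this realization is contractible.

\begin{lem}\label{graphs}
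The classifying space $B\mathcal G$ is contractible.
\end{lem}

\begin{proof}
An edge that survives a collapse is separating afterward exactly when it was separating before. Collapsing all separating edges is therefore a functor onto $\mathcal G_1$, and it receives a natural transformation from the identity. So $B\mathcal G\simeq B\mathcal G_1$.

Erasing the vertices of valence two is a functor $\mathcal G_1\to\mathcal G_2$. An object over $\Gamma\in\mathcal G_2$ assigns to each edge of $\Gamma$ the nonempty ordered set of segments into which it is divided. A morphism consists of a collapse $\Gamma\to\Gamma'$ and, for each surviving edge, an order-preserving injection of its new set of segments into the old one. Hence the functor is cofibered, and its fibers are products of copies of the opposite of the category of nonempty finite ordered sets and injections. The latter is contractible, by the natural inclusions $S\to S\sqcup\{*\}\leftarrow\{*\}$. Quillen's Theorem A \cite{Q} gives $B\mathcal G_1\simeq B\mathcal G_2$.
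\end{proof}

\subsection{Connectivity of the marked space}\label{proof of main}

A collapse $\Gamma\to\Gamma'$ induces a map $\E(\Gamma)\to\E(\Gamma')$ which forgets the discs belonging to the forest. The new pieces are simply connected by van Kampen's theorem. Thus $\E$ is a functor on $\mathcal G$, and we put
\[
\mathcal H=\hocolim_{\Gamma\in\mathcal G}\E(\Gamma).
\]
Let $\mathcal F$ be the space of marked admissible pairs. A marking of the dual graph is a marking of the domain, so forgetting the cut system defines a map $\mathcal H\to\mathcal F$.

\begin{lem}\label{hocolim}
The space $\mathcal H$ is $(n-3)$-connected.
\end{lem}

\begin{proof}
Every graph collapses to one with a single vertex. By Proposition \ref{connectivity}, each $\E(\Gamma)$ is therefore connected and maps, within the diagram, to an $(n-3)$-connected space.

By van Kampen's theorem, the kernel of $\pi_1(\mathcal H)\to\pi_1(B\mathcal G)$ is normally generated by the images of the groups $\pi_1(\E(\Gamma))$. These images are trivial because $n-3\ge1$. So $\mathcal H$ is simply connected by Lemma \ref{graphs}.

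Consider the spectral sequence $H_p(\mathcal G;H_q(\E))\Rightarrow H_{p+q}(\mathcal H)$ of \cite[XII.5]{BK}. The row $q=0$ is the homology of a point, and the rows $0<q<n-3$ vanish. The term $H_0(\mathcal G;H_{n-3}(\E))$ is the colimit of the groups $H_{n-3}(\E(\Gamma))$, and it vanishes because each of them maps to a zero group. The Hurewicz theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\widetilde\M_g^n$ is nonempty, by Proposition \ref{deformation} applied to a thickened graph with a Morse function for its handle decomposition. Take a family in $\widetilde\M_g^n$ over $S^d$, $d\le n-3$. After a homotopy, it carries the data $(N_z,f_z)$ and $\sigma_i(z)$ of Proposition \ref{existence of cuts}.

Triangulate $S^d$ so finely that each closed simplex lies in some $Z_i$. For a closed simplex $\Delta$ and $z\in\Delta$ let
\[
\sigma_\Delta(z)=\bigcup_{i:\,\Delta\subset Z_i}\sigma_i(z).
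\]
This family of cut systems has a constant marked dual graph $\Gamma_\Delta$, and it defines a map $\Delta\to\E(\Gamma_\Delta)$. If $\Delta'$ is a face of $\Delta$, then $\sigma_{\Delta'}\supset\sigma_\Delta$ over $\Delta'$. The additional discs correspond to a forest, since the pieces of $\sigma_\Delta$ are simply connected. We obtain collapses $\Gamma_{\Delta'}\to\Gamma_\Delta$, which form a functor on the poset of simplices and are compatible with the maps just defined.

Passing to homotopy colimits, we see that the map $z\mapsto(N_z,f_z)$ factors up to homotopy as
\[
S^d\simeq\hocolim_\Delta\Delta\longrightarrow\mathcal H\longrightarrow\mathcal F .
\]
It is null-homotopic by Lemma \ref{hocolim}. By Corollary \ref{consequences}(1), the family is null-homotopic in $\widetilde\M_g^n$. Hence this space is $(n-3)$-connected. It is the homotopy fiber of \eqref{monodromy}, so the other assertions follow.
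\end{proof}

\subsection{Simultaneous pinching}\label{pinching}

We use the following result from \cite[Section 2.4]{G}: if closed connected hypersurfaces converge in $C^4$ to a mean-convex one, then their arrival time functions, extended by zero, converge uniformly on $\R^n$.

\begin{proof}[Proof of Corollary \ref{flow}]
Choose a matrix in $GL_g(\mathbb Z)$ whose characteristic polynomial is irreducible over $\Q$. Since $\Out(F_g)\to GL_g(\mathbb Z)$ is onto, Theorem \ref{main} provides a class of loops with this monodromy on $H_1(\Omega;\Q)$. Take any loop in the class, and suppose that $\beta$ assumes the value $j$ for each of its members.

Let $L_t$ be the image of $H_1(\{u>t\};\Q)$ in $H_1(\Omega;\Q)$. These subspaces are nested, so exactly one of them has dimension $j$. They are right-continuous in $t$, so this subspace equals $L_s$ for all $s$ in some interval $[t,t+2\epsilon]$ with $t,\epsilon>0$. For a nearby hypersurface, with arrival time $u'$, we have
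\[
\{u>t+2\epsilon\}\subset\{u'>t+\epsilon\}\subset\{u>t\},
\]
and hence $L'_{t+\epsilon}=L_t$. The subspace of dimension $j$ is thus locally constant along the loop. It is then invariant under the monodromy, which contradicts irreducibility.
\end{proof}

\subsection{Appendix: Systems of arcs}

Fix disjoint closed round balls $B_v\subset\R^n$, one for each vertex of a graph $\Gamma$, and let $W$ be the complement of their interiors. Let $\mathcal A'$ be the space of systems of smooth maps $\gamma_e:[-1,1]\to W$, one for each edge, which meet $\partial W$ exactly at their endpoints, transversally, and on the spheres prescribed by $\Gamma$. Let $\mathcal A\subset\mathcal A'$ consist of the systems of disjoint embeddings.

\begin{lem}\label{arcs}
For $n\ge4$ the space $\mathcal A$ is $(n-4)$-connected. If $\Gamma$ has only one vertex, it is $(n-3)$-connected.
\end{lem}

\begin{proof}
Up to weak equivalence, $\mathcal A'$ is a product of spaces of paths in $W$ with ends on boundary spheres. Since $W$ and the spheres are $(n-2)$-connected, $\mathcal A'$ is $(n-3)$-connected. So a family in $\mathcal A$ over $S^d$, $d\le n-3$, extends to a generic family in $\mathcal A'$ over $D^{d+1}$. A vanishing derivative or a coincidence of endpoints occurs in codimension $n-1$, and an interior double point in codimension $n-2$. This proves the first assertion.

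Now let $d=n-3$, and let there be one ball. The extension leaves $\mathcal A$ at finitely many parameters. At each of them there is exactly one double point, with independent tangent vectors, and the family crosses this stratum transversally. It suffices to show that a small sphere linking the stratum is null-homotopic in $\mathcal A$.

For two given edges, which may coincide, the stratum is connected. Indeed, we can move the double point and its two tangent vectors to any other position. The remaining subarcs can then be matched, because $W$ minus a point is simply connected, $\partial W$ is connected, and homotopic systems of arcs are isotopic when $n\ge4$.

We may therefore choose the position of the double point. In a boundary chart $(y,t)\in\R^{n-1}\times[0,3)$, let the two strands be end segments of the arcs, given over $0\le t\le2$ by $y=0$ and $y=\delta(t)$. Let the chart meet no other strand. The linking sphere is then a family of nowhere vanishing maps $\delta:[0,2]\to\R^{n-1}$ with a fixed germ at $t=2$. Since the endpoint $\delta(0)$ is free to move, the space of all such maps is contractible.
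\end{proof}

\end{document}
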